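\documentclass{amsart}
\usepackage{amssymb,mathrsfs,amsmath,amsthm}
\usepackage[textwidth=16cm,textheight=24cm,centering]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{assumption}[proposition]{Assumption}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\Wi}{\mathcal W_{\rm inc}}
\newcommand{\Wa}{\mathcal W^{\rm app}}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\VV}{\mathbb V}
\newcommand{\sO}{\mathscr O}
\newcommand{\sB}{\mathscr B}
\newcommand{\sS}{\mathscr S}
\newcommand{\sT}{\mathscr T}
\newcommand{\G}{\mathsf G}
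\newcommand{\su}{\mathsf u}
\newcommand{\sbb}{\mathsf b}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Overturning at a near-critical slope]{Overturning of internal gravity waves at a near-critical slope\\ and validity of the Dauxois--Young expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dauxois and Young described formally the reflection of an internal gravity wave from a slope of nearly critical inclination, for viscosity $\eps^6$, incident amplitude $\eps^3$ and times of order $\eps^{-2}$. They predicted a boundary layer governed by a linear amplitude equation, a radiated second harmonic, and the overturning of the stratification. Earlier proofs of validity stop at amplitude $\eps^4$ and, at that amplitude, at logarithmic times.

We prove the theory in its original scaling, to all orders and up to time $T\eps^{-2}$ for every $T$. The setting is the two-dimensional Boussinesq system in the half-plane with the no-slip condition, and the incident wave is a finite-energy packet launched from rest, with an envelope of Gevrey regularity in time. As a consequence the stratification does overturn, and we determine the sharp amplitude threshold, an explicit multiple of $\nu^{2/3}$. The expansion stays valid after overturning, even when the gradients in the layer tend to infinity. The proof measures regularity along the vector field that follows the phase of the wave on the slope.
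\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the two-dimensional Boussinesq equations above a flat slope of inclination $\gamma\in(0,\frac\pi2)$,
\begin{equation}\label{eq:system}
\begin{aligned}
\de_t u-b\sin\gamma+\de_xp-\nu\Delta u&=-\delta(u\de_x+w\de_y)u+F_u,\\
\de_t w-b\cos\gamma+\de_yp-\nu\Delta w&=-\delta(u\de_x+w\de_y)w+F_w,\\
\de_t b+u\sin\gamma+w\cos\gamma-\kappa\Delta b&=-\delta(u\de_x+w\de_y)b+F_b,\\
\de_xu+\de_yw&=0,
\end{aligned}
\end{equation}
in $\R^2_+=\{y>0\}$, with the boundary conditions used in \cite{BDSR,BP},
\begin{equation}\label{eq:bc}
u=w=\de_yb=0\qquad\text{on }y=0 .
\end{equation}
The coordinate $x$ runs along the slope, and the buoyancy frequency of the rest state is $1$. The viscosity and the diffusivity are
\[
\nu=\nu_0\eps^6,\qquad \kappa=\kappa_0\eps^6,\qquad 0<\eps\ll1 .
\]
The force $F$ serves only to launch the incident wave. The unknown $\W=(u,w,b)^T$ has size one in that wave, so $\delta$ is its physical amplitude. The total buoyancy is $x\sin\gamma+y\cos\gamma+\delta b$, and its derivative along the true vertical is
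\begin{equation}\label{eq:N2}
\mathcal N^2=1+\delta(\sin\gamma\,\de_xb+\cos\gamma\,\de_yb).
\end{equation}
The stratification is \emph{overturned} where $\mathcal N^2<0$: there, heavy fluid lies above light fluid.

\subsection*{The predictions of Dauxois and Young}
An internal wave of frequency $\omega$ travels at the angle $\arcsin\omega$ to the horizontal. When $\omega=\sin\gamma$ the reflected ray lies along the slope, and the inviscid linear theory gives it infinite amplitude \cite{Phillips}. This focusing is regarded as a source of mixing at the ocean floor. Dauxois and Young \cite{DY} resolved the singularity by matched asymptotics in the limit
\begin{equation}\label{eq:DYscaling}
\delta\sim\eps^3,\qquad |\omega-\sin\gamma|\lesssim\eps^2,\qquad t\sim\eps^{-2}.
\end{equation}
They made three predictions.
\begin{enumerate}
\item The reflected wave is confined to a layer of width $\eps^2$, where it is amplified by $\eps^{-2}$. Its amplitude solves a linear equation, because the resonant cubic terms cancel.
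\item The layer emits a second harmonic, $\eps$ times smaller than the incident wave.
\item The stratification overturns in the layer.
\end{enumerate}
Both the overturning and the harmonics have been observed in the laboratory \cite{DDF,GDDSV}.

\subsection*{Earlier work and the results of this paper}
The mathematical study began with Bianchini, Dalibard and Saint-Raymond \cite{BDSR}. They found a second layer, of width $\eps^3$, which restores the boundary condition on $b$ discarded in \cite{DY}. They also built an approximate solution from wave packets and estimated its error in $L^2$. Bianchini and Paul \cite{BP} treated beams with a broad spectrum and removed an artificial corrector needed in \cite{BDSR} for the mean flow. Using the cubic cancellation, they continued the expansion to higher order at the level of consistency. Linear results in related settings are in \cite{BO,JW}.

In both \cite{BDSR} and \cite{BP} the error is bounded by Gronwall's inequality, with the rate $\delta\|\nabla\Wa\|_{L^\infty}$. In our normalization this rate is of order $\delta\eps^{-4}$. For $\delta\sim\eps^4$ one reaches times $O(|\log\eps|)$, during which the amplitude of the layer hardly changes. For $\delta\sim\eps^3$ one does not reach a single wave period. This is not merely a technical obstacle. The layer becomes statically unstable, and even plane internal waves of small amplitude are nonlinearly unstable \cite{BFM}. To our knowledge, neither the validity of the expansion in the regime \eqref{eq:DYscaling} nor the overturning has been proved.

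We prove all three predictions, for every amplitude $\delta\le\eps^3$ and up to time $T\eps^{-2}$ with $T$ arbitrary. The expansion holds to all orders in every Sobolev norm (Theorem \ref{thm:main1}). Its first terms are those of \cite{DY}, together with the thin layer of \cite{BDSR} (Theorem \ref{thm:main2}). Overturning occurs exactly above a threshold $\delta\sim\eps^4/\Sigma^*$, with $\Sigma^*$ computed from the amplitude equation (Theorem \ref{thm:main3}). We make no smallness assumption on the envelope and impose no sign or convexity condition on the layer.

The main point is the stability estimate. Heuristically, a disturbance with wavenumber $k$ along the slope may grow at the rate $\min(\eps|k|,\eps^{-1})$ when $\delta=\eps^3$. Analyticity in $x$ alone does not compensate for this over the time $\eps^{-2}$. However, the phase of the incident wave runs along the slope with speed $\sin\gamma$. In the frame moving with that speed the reflected wave is almost steady, while a short disturbance oscillates with frequency about $|k|\sin\gamma$. An envelope of Gevrey class $\sigma$ in $\eps^2t$ excites such a disturbance only at the level $\exp(-(|k|\eps^{-2})^{1/\sigma})$, and this beats the growth if $\sigma<\frac43$. We therefore estimate about $\eps^{-3}$ derivatives along
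\begin{equation}\label{eq:Gamma}
\Gamma=\eps^{-2}(\de_t+\sin\gamma\,\de_x),
\end{equation}
and recover $\de_x$ from $\Gamma$ through the equation. Wavenumbers of order one still grow too fast in the naive estimate. For them we show that every production term contains a non-resonant factor, and that this factor is small inside the layer.

Norms with a decreasing radius are a classical tool for boundary layers; see \cite{SC,GMM}, where they involve space derivatives. Tangential derivatives are controlled through the motion of the wall in the steady problem of Guo and Nguyen \cite{GN}. The complex unknown and the cancellation in Section \ref{sec:nonlin} are due to Dauxois and Young.

\subsection*{Notation}
We set $s=\sin\gamma$, $c=\cos\gamma$, $d=\frac12(\nu_0+\kappa_0)$ and
\begin{equation}\label{eq:var}
\tau=\eps^2t,\qquad X=\eps^2x,\qquad\theta=x-st,\qquad Y=y/\eps^2,\qquad\zeta=y/\eps^3 .
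\end{equation}
The trace on $y=0$ is written $f|_0$. For a function of $Y$ we put $If(Y)=\int_Y^\infty f$, and likewise for $\zeta$. The norm and scalar product of $L^2$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. With $\nabla p=(\de_xp,\de_yp,0)^T$, $Q(\W,\W')=(u\de_x+w\de_y)\W'$ and
\[
\mathsf L=\begin{pmatrix}0&0&-s\\0&0&-c\\ s&c&0\end{pmatrix},\qquad
\mathsf L_2=\begin{pmatrix}0&-s\\ s&0\end{pmatrix},\qquad
\mathsf D=\operatorname{diag}(\nu_0,\nu_0,\kappa_0),\qquad \mathsf D_2=\operatorname{diag}(\nu_0,\kappa_0),
\]
system \eqref{eq:system} reads $\de_t\W+\mathsf L\W+\nabla p-\eps^6\mathsf D\Delta\W+\delta Q(\W,\W)=F$. We call $\W$ divergence free if $(u,w)$ is. Constants never depend on $\eps$ or $\delta$, and $\eps$ is always small enough.

\section{Main results}\label{sec:results}

Fix $T>0$ and $1<\sigma<\frac43$.

\begin{definition}[Profiles]\label{def:prof}
A \emph{profile} is a family, indexed by $\eps$ and $\delta$, of functions
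\[
f=\sum_{|n|\le n_0}f_ne^{in\theta},\qquad f_n=\int_{|\xi|\le\xi_0}\hat f_n(\tau,\xi,\cdot)\,e^{i\xi X}\,d\xi ,
\]
defined for $\tau\le T$ and vanishing for $\tau\le-2$, with $n_0,\xi_0$ fixed. The dot stands for the normal variable. For each seminorm $|\cdot|$ in the list below, we require a constant $C$ such that
\[
|\de_\tau^j\hat f_n(\tau,\xi)|\le C^{j+1}j!^\sigma\qquad\text{for all }j,n,\tau,\xi .
\]
\begin{itemize}
\item Outer profiles, $f\in\sO$: the variable is $y\ge0$, and the seminorms are $\|\de_y^\ell f\|_{L^\infty}+\eps\|\de_y^\ell f\|_{L^2}$, $\ell\ge0$.
\item Layer profiles, $f\in\sB$: the variable is $Y\ge0$, with the Schwartz seminorms.
\item Sublayer profiles, $f\in\sS$: the variable is $\zeta\ge0$, with the Schwartz seminorms.
\item Traces, $f\in\sT$: there is no normal variable, and $|\cdot|$ is the modulus.
\end{itemize}
\end{definition}

Through \eqref{eq:var} a profile is a function of $(t,x,y)$, and
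\begin{equation}\label{eq:deriv}
\de_t=-s\de_\theta+\eps^2\de_\tau,\qquad\de_x=\de_\theta+\eps^2\de_X,\qquad\Gamma=\de_\tau+s\de_X .
\end{equation}

\begin{definition}[Incident wave]
An \emph{envelope} is a complex function $g(\tau,X)=\int\hat g(\tau,\xi)e^{i\xi X}d\xi$, where $\hat g$ has compact support in $[0,\infty)\times\R$ and $|\de_\tau^j\hat g|\le C^{j+1}j!^\sigma$ on $\R^2$. With $m_0=\cot2\gamma$ and $c_g=4s^2c^3$, the \emph{incident wave} is
\begin{equation}\label{eq:inc}
\Wi=\Re\Big[g\big(\tau+\eps^2y/c_g,\,X+\eps^2m_0y\big)\,e^{i(\theta+m_0y)}\,\mathbf e\Big],\qquad
\mathbf e=\Big(im_0,\,-i,\,-\frac1{\sin2\gamma}\Big)^T .
\end{equation}
\end{definition}

This is a packet of finite energy and critical frequency $s$, whose front reaches the slope at $t=0$. A detuning of order $\eps^2$ amounts to a factor $e^{i\omega_1\tau}$ in $g$.

\begin{assumption}\label{ass}
The numbers $\gamma\in(0,\frac\pi2)$, $\nu_0,\kappa_0>0$ and the envelope $g$ are fixed and arbitrary, and
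\[
\delta=\alpha\eps^3,\qquad 0\le\alpha\le1 .
\]
The fluid is at rest for $\tau\le-2$, and $F=\eps^2\chi'(\tau)\Wi$. Here $\chi$ is a fixed function of Gevrey class $\sigma$, equal to $0$ for $\tau\le-2$ and to $1$ for $\tau\ge-1$.
\end{assumption}

The force is a wave-maker. It acts only for $-2\le\tau\le-1$ and $y\ge c_g\eps^{-2}$, so it is switched off before the wave arrives. Since $g$ may be large, the bound $\alpha\le1$ is a normalization.

\begin{remark}[The Leray solution]\label{rmk:leray}
Problem \eqref{eq:system}--\eqref{eq:bc} has a unique global Leray solution $\W$; see \cite{BDSR}. The force is smooth and all data vanish for $\tau\le-2$, so every compatibility condition holds. By the classical two-dimensional regularity theory \cite{Temam}, $\W$ is then smooth in time with values in each $H^\ell(\R^2_+)$. We use this fact only qualitatively.
\end{remark}

\begin{theorem}[Validity to all orders]\label{thm:main1}
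Let Assumption \ref{ass} hold. For all integers $N,\ell$ there are profiles $W^o\in\sO^3$, $U,B\in\sB$ and $\su,\sbb\in\sS$ such that
\begin{equation}\label{eq:ansatz}
\Wa=W^o+\begin{pmatrix}\eps^{-2}U\\ I\de_xU\\ \eps^{-2}B\end{pmatrix}+\begin{pmatrix}\eps^{-1}\su\\ \eps^2I\de_x\su\\ \eps^{-1}\sbb\end{pmatrix}
\end{equation}
satisfies
\[
\sup_{t\le T\eps^{-2}}\|\W(t)-\Wa(t)\|_{H^\ell(\R^2_+)}\le C\eps^N .
\]
\end{theorem}

The profiles are obtained by solving finitely many linear problems with constant coefficients. To describe the first ones, let $\A(\tau,X,Y)\in\sB$ be the solution, given by Lemma \ref{lem:layer}, of
\begin{equation}\label{eq:DY}
\de_\tau\A-d\,\de_Y^2\A-c\int_Y^\infty\A\,dY'=0,\qquad\A|_0=0,\qquad\int_0^\infty\A\,dY=g .
\end{equation}
It vanishes for $\tau\le0$. Written for $\int_0^Y\A$, this is the amplitude equation \cite[(3.20)]{DY}, up to normalization. Let $\W_{\rm II}$ be the divergence-free solution of finite energy of
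\begin{equation}\label{eq:II}
\de_t\W_{\rm II}+\mathsf L\W_{\rm II}+\nabla p=0,\qquad
w_{\rm II}|_0=-\frac1s\,\de_x\Re\Big(e^{2i\theta}\int_0^\infty\A^2\,dY\Big),
\end{equation}
which vanishes for $\tau\le0$. It belongs to $\sO^3$ by Lemma \ref{lem:outer}. Finally, set
\[
S=(1-i)\sqrt{\frac{s(\nu_0+\kappa_0)}{2\nu_0\kappa_0}} .
\]

\begin{theorem}[The Dauxois--Young expansion]\label{thm:main2}
Let Assumption \ref{ass} hold. Uniformly for $t\le T\eps^{-2}$ and $(x,y)\in\R^2_+$, we have $\de_x\W=O(\eps^{-2})$ and
\begin{align}
\eps^2(u+ib)&=\A e^{i\theta}+O(\eps),\qquad w=\chi w_{\rm inc}+\Re(ie^{i\theta}I\A)+O(\eps),\label{eq:exp1}\\
\eps^4\de_yu&=\Re\Big[e^{i\theta}\Big(\de_Y\A+\frac{\kappa_0}{\nu_0}\,\de_Y\A|_0\,e^{-S\zeta}\Big)\Big]+O(\eps),\label{eq:exp2}\\
\eps^4\de_yb&=\Im\Big[e^{i\theta}\big(\de_Y\A-\de_Y\A|_0\,e^{-S\zeta}\big)\Big]+O(\eps).\label{eq:exp3}
\end{align}
Outside the layers, uniformly for $y\ge\eps$,
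\begin{equation}\label{eq:exp4}
\W=\chi\Wi+\alpha\eps\,\W_{\rm II}+O(\eps^2).
\end{equation}
\end{theorem}

Formulas \eqref{eq:exp4} and \eqref{eq:II} are the predictions \cite[(2.27), (3.19)]{DY}. In particular, the second harmonic is the only signal that leaves the layer at order $\eps$. If $g$ is real, so is $\A$, and $\int\A^2\,dY>0$ whenever $g(\tau,X)\neq0$.

We turn to overturning. Put $\beta_*=\max_{r\ge0}|1-e^{-(1-i)r}|\approx1.07$ and
\[
\Sigma(\tau)=c\,\sup_X\,\max\Big\{\sup_{Y\ge0}|\de_Y\A(\tau,X,Y)|,\ \beta_*|\de_Y\A(\tau,X,0)|\Big\},\qquad\Sigma^*=\max_{0\le\tau\le T}\Sigma(\tau).
\]

\begin{theorem}[Overturning and its threshold]\label{thm:main3}
Let Assumption \ref{ass} hold. Uniformly for $t\le T\eps^{-2}$,
\begin{equation}\label{eq:infN}
\inf_{\R^2_+}\mathcal N^2(t)=1-\frac{\delta}{\eps^4}\Big(\Sigma(\eps^2t)+O(\eps^{1/2})\Big).
\end{equation}
If $g$ does not vanish identically for $0\le\tau\le T$, then $\Sigma^*>0$, and for fixed $a>0$ and small $\eps$ the following hold.
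\begin{enumerate}
\item[(i)] If $a<1/\Sigma^*$ and $\delta\le a\eps^4$, then $\mathcal N^2>0$ everywhere up to time $T\eps^{-2}$.
\item[(ii)] If $a>1/\Sigma^*$ and $a\eps^4\le\delta\le\eps^3$, the stratification overturns. More precisely, for each $\tau\le T$ with $a\Sigma(\tau)>1$, it is overturned at time $\tau\eps^{-2}$ on a nonempty open set.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof, given Theorem \ref{thm:main2}]
By \eqref{eq:N2} and \eqref{eq:exp3},
\[
\mathcal N^2=1+\delta\eps^{-4}\big(c\Im(e^{i\theta}\Phi)+O(\eps)\big),\qquad\Phi=\de_Y\A-\de_Y\A|_0\,e^{-S\zeta}.
\]
As $x$ runs over an interval of length $2\pi$, the phase $\theta$ takes every value and $X$ changes by $O(\eps^2)$. Hence the infimum of $\Im(e^{i\theta}\Phi)$ is $-\sup|\Phi|+O(\eps^2)$. For $y\le\eps^{5/2}$ we have $\Phi=\de_Y\A|_0(1-e^{-S\zeta})+O(\eps^{1/2})$. For $y\ge\eps^{5/2}$ we have $\Phi=\de_Y\A+O(\eps)$. This gives \eqref{eq:infN}, and (i) and (ii) follow. If $\Sigma^*=0$, then $\A=0$, and $g=0$ for $\tau\le T$ by \eqref{eq:DY}.
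\end{proof}

\begin{remark}[Small data overturn]
Take $\delta=a\eps^4$ with $a>1/\Sigma^*$. For $t\ge0$ the physical perturbation $\delta\W$ solves the unforced equations. Its value at $t=0$ is $O(\eps)$ in $W^{1,\infty}$ by Theorem \ref{thm:main2}, since $\A=0$ at that time. It is $O(\eps^2)$ in $L^2$ by the energy inequality. Nevertheless the stratification overturns. For $\delta=\eps^3$, the infimum of $\mathcal N^2$ reaches values of order $-\eps^{-1}$, and the expansion continues to hold.
\end{remark}

\begin{remark}[Scope]
The theorems concern the exact solution produced by the wave-maker. They do not assert stability under arbitrary perturbations of size $\eps^N$, which we do not expect. The packet is many wavelengths wide, as in \cite{DY,BDSR}; the narrow beams of \cite{BP} are not covered. We do not know whether the exponent $\frac43$ is optimal.
\end{remark}

\subsection*{Plan of the paper}
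Section \ref{sec:lin} solves the linear problems in the outer region, the layer and the sublayer. Section \ref{sec:nonlin} builds approximate solutions of any order. Section \ref{sec:stab} contains the stability estimate and the proofs of Theorems \ref{thm:main1} and \ref{thm:main2}.

\section{Linear analysis}\label{sec:lin}

\subsection{Operations on profiles}\label{sec:ops}
Each class of Definition \ref{def:prof} is stable under products, conjugation, extraction of a harmonic $f_n$, and derivatives in its own variables. Traces of profiles belong to $\sT$, multiplication by $\sT$ preserves each class, and $I$ acts on $\sB$ and on $\sS$. If $f\in\sO$ is written in the variable $Y$, multiplication by $f$ or by $\eps^{-2}(f-f|_0)$ preserves $\sB$. If $f\in\sO\cup\sB$ is written in the variable $\zeta$, multiplication by $f$ or by $\eps^{-1}(f-f|_0)$ preserves $\sS$. All this follows from Taylor's formula, Leibniz's rule and the inequality $\binom ji i!^\sigma(j-i)!^\sigma\le j!^\sigma$.

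We solve linear problems by the Laplace transform in $\tau$, with dual variable $\lambda$. We write $a\lesssim_\lambda a'$ if $a\le C|\lambda|^Ma'$ for $\Re\lambda\ge1$, with $C,M$ independent of $\eps$ and $\xi$.

\begin{lemma}\label{lem:mult}
Let $\mathsf K(\lambda)$ be linear maps acting in the normal variable, holomorphic for $\Re\lambda>0$, and possibly depending on $\eps,n,\xi$. Suppose that each seminorm of $\mathsf K(\lambda)f$ is $\lesssim_\lambda$ a finite sum of seminorms of $f$. Then $\mathsf K(\de_\tau)$ maps profiles to profiles, and $\mathsf K(\de_\tau)f(\tau)$ depends only on the values of $f$ up to time $\tau$.
\end{lemma}

\begin{proof}
Given a seminorm, take the corresponding integer $M$. The inverse Laplace transform $\mathsf k$ of $\lambda^{-M-2}\mathsf K(\lambda)$ vanishes for $\tau<0$ and is $O(e^\tau)$. We have $\mathsf K(\de_\tau)f=\mathsf k*\de_\tau^{M+2}f$. This operator commutes with $\de_\tau$, and $(j+M+2)!\le C^{j+1}j!$.
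\end{proof}

For real profiles we solve for $n\ge0$, take the real part when $n=0$, and obtain $n<0$ by conjugation.

\subsection{The outer region}

\begin{lemma}\label{lem:outer}
Let $f\in\sO^3$, and let $h\in\sT$ have no harmonics $\pm1$. There is a divergence-free $W\in\sO^3$, depending linearly on $(f,h)$, such that
\begin{equation}\label{eq:outer}
\de_tW+\mathsf LW+\nabla p=\eps^2f,\qquad w_n|_0=-(\de_xh)_n\quad\text{for }n\ne\pm1 .
\end{equation}
If $f=\chi'\Wi$ and $h=0$, then $W\in\chi\Wi+\eps^2\sO^3$.
\end{lemma}

\begin{proof}
Fix $n$ and $\xi$. Then $\de_x$ becomes $ik$ with $k=n+\eps^2\xi$, and $\de_t$ becomes $z=\eps^2\lambda-ins$. We may assume $k\neq0$. For a fixed real number $\omega\ne-ns$ we have
\begin{equation}\label{eq:zlow}
|z-i\omega|^{-1}\lesssim_\lambda1 .
\end{equation}
Indeed, either $\eps^2|\lambda|\le\frac12|\omega+ns|$, or $\Re z\ge\eps^2\ge|\omega+ns|/(2|\lambda|)$.

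\emph{Step 1: the whole line.} Extend $f$ to $y<0$ by Seeley's operator \cite{Seeley}, chosen to use only the values on $[0,1]$. It is linear and bounded on all $W^{\ell,\infty}$ and $H^\ell$. Let $m$ be dual to $y$, and write $(u,w)=(im\psi,-ik\psi)$. The equations become
\begin{equation}\label{eq:psi}
P\psi=-i\eps^2\big[z(mf_u-kf_w)+(sm-ck)f_b\big],\qquad zb=\eps^2f_b-i(sm-ck)\psi,
\end{equation}
where
\[
P=z^2(k^2+m^2)+(sm-ck)^2=(z^2+s^2)m^2-2sckm+(z^2+c^2)k^2 .
\]
For $\Re z>0$ this polynomial in $m$ has degree two and no real root. Its roots tend to $\pm i|k|$ as $z\to+\infty$. So they can be labelled $m_\pm$, with $\pm\Im m_\pm>0$, and they are holomorphic in $z$.

The solution is $W^1=\mathsf R(m)f$, where the entries of $\mathsf R$ are polynomials of degree at most two divided by $P$. Since $\mathsf L$ is skew-symmetric, the energy identity gives $|\mathsf R(m)|\le\eps^2/\Re z\le1$. By Lemma \ref{lem:rational}, $\mathsf R$ is bounded on $L^2$ and on $L^\infty$, uniformly in all parameters. It also commutes with $\de_y$. For $n=\pm1$ we take $W=W^1$.

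\emph{Step 2: the boundary condition for $n\neq\pm1$.} By \eqref{eq:zlow}, $|z^2+s^2|^{-1}\lesssim_\lambda1$, and hence $|m_+|\lesssim_\lambda|k|$. Consider the homogeneous solution
\[
\mathcal E=\big(im_+,\,-ik,\,-i(sm_+-ck)/z\big)^Te^{im_+y}.
\]
The square of the third entry of the vector is $k^2+m_+^2$, so $\|\mathcal E\|_{L^\infty}\lesssim_\lambda|k|$. The pressure is given by $ikp=-zu+sb$, so $|p(0)|\lesssim_\lambda1$. The energy identity $\Re z\,\|\mathcal E\|^2=\Re(p\bar w)|_0$ then gives $\eps\|\mathcal E\|\lesssim_\lambda1$. Set
\[
W=W^1+W^2+\hat h_n\,\mathcal E,\qquad W^2=\frac{w^1|_0}{ik}\,\mathcal E .
\]
We have $\|W^2\|_{L^\infty}\lesssim_\lambda\|f\|_{L^\infty}$. The field $W^1+W^2$ has zero normal trace, so the energy identity on the half-line gives $\|W^1+W^2\|\le\|f\|$. Thus $\|W^2\|\le C\|f\|$. Each derivative of $\mathcal E$ costs a factor $|m_+|\lesssim_\lambda1$. All these bounds are uniform as $k\to0$, and Lemma \ref{lem:mult} gives $W\in\sO^3$.

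\emph{Step 3: the incident wave.} Let $f=\chi'\Wi$, which is extended by zero, and $n=1$. We drop the factor $\frac12$ coming from the real part. Put $\psi_0=\chi(\tau)\hat g(\tau+\eps^2y/c_g,\xi)e^{ikm_0y}$ for $y\in\R$. The polynomial $P$ vanishes at $z=-is$, $m=km_0$. At this point, for $k=1$,
\[
sm_0-c=-\frac1{2c},\qquad\de_zP=-\frac{2is}{\sin^22\gamma},\qquad\de_mP=-2sc,\qquad\text{so that}\quad\de_zP-\frac i{c_g}\de_mP=0 .
\]
It follows that $P\psi_0=-2is(\sin2\gamma)^{-2}\eps^2\chi'\hat g\,e^{ikm_0y}$, up to $\eps^4$ times an outer profile on the whole line. Inserting $f=\chi'\hat g\,e^{ikm_0y}\mathbf e$ in the right-hand side of the first equation of \eqref{eq:psi} gives the same expression, with the same accuracy.

For real $m$ we have $|P|\ge k^2|z|\Re z$, so $|\eps^2/P|\lesssim_\lambda1$ by \eqref{eq:zlow}. Lemmas \ref{lem:rational} and \ref{lem:mult} yield $\psi-\psi_0\in\eps^2\sO$. The second equation of \eqref{eq:psi} and \eqref{eq:zlow} then give $b+\psi_0/\sin2\gamma\in\eps^2\sO$.
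\end{proof}

\subsection{The layer of width $\eps^2$}

\begin{lemma}\label{lem:layer}
Let $f\in\sB$ and $a_0,a_1\in\sT$ be independent of $\theta$. There is a unique $A\in\sB$, independent of $\theta$, such that
\[
\de_\tau A-d\,\de_Y^2A-cIA=f,\qquad A|_0=a_0,\qquad IA|_0=a_1 .
\]
\end{lemma}

\begin{proof}
If the data vanish, $\Re\langle IA,A\rangle=\frac12|IA|_0|^2=0$, so the norm of $A$ in $L^2_Y$ cannot increase. This proves uniqueness. For existence put $\Psi=-IA$. After the Laplace transform the problem reads
\[
-d\prod_{j=1}^3(\de_Y+M_j)\Psi=f,\qquad\Psi(0)=-a_1,\qquad\Psi'(0)=a_0,
\]
where the $M_j$ are the roots of $dM^3-\lambda M+c$. From $\lambda=dM^2+c/M$ we get $|M|+|M|^{-1}\lesssim_\lambda1$ and
\[
\Re\lambda\le d(\Re M)^2+c\,|\Re M|\,|M|^{-2}.
\]
So no root is imaginary when $\Re\lambda>0$, and $|\Re M|^{-1}\lesssim_\lambda1$. For large real $\lambda$ the roots are close to $c/\lambda$ and $\pm\sqrt{\lambda/d}$. Hence we can label them so that $\Re M_1,\Re M_2>0>\Re M_3$.

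We set $\Phi(Y)=d^{-1}\int_Y^\infty e^{M_3(Y'-Y)}f(Y')\,dY'$ and solve the Cauchy problem $(\de_Y+M_1)(\de_Y+M_2)\Psi=\Phi$ from $Y=0$. The result is holomorphic in $\lambda$, because $M_3$, $M_1+M_2$ and $M_1M_2$ are. Each of the three integrations has an exponential kernel with decay rate $|\Re M_j|$, so it obeys bounds $\lesssim_\lambda$ in the Schwartz class. Lemma \ref{lem:mult} concludes.
\end{proof}

In particular, the Laplace transform of $\A$ is that of $g$ multiplied by
\[
\frac{M_1M_2}{M_2-M_1}\big(e^{-M_1Y}-e^{-M_2Y}\big).
\]
As $d\to0$ with $Y>0$ fixed, this factor tends to $\frac c\lambda e^{-cY/\lambda}$, the transform of $cJ_0(2\sqrt{cY\tau})$. This is the Bessel function solution of \cite{DY}.

\subsection{The sublayer of width $\eps^3$}

\begin{lemma}\label{lem:sub}
Given $f\in\sS^2$, one can solve
\[
(-s\de_\theta+\mathsf L_2-\mathsf D_2\de_\zeta^2)(\su,\sbb)^T=f
\]
in $\sS^2$, linearly in the data, prescribing in $\sT$ the trace $\de_\zeta\sbb|_0$ and the traces $\su_n|_0$ for $n\neq\pm1$. For $n=1$ and $f=0$ the solution is a multiple of $(-i\kappa_0/\nu_0,1)^Te^{-S\zeta}$.
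\end{lemma}

\begin{proof}
The matrix $-ins+\mathsf L_2$ is skew-Hermitian, with eigenvalues $-is(n\pm1)$. So $\mathsf D_2^{-1}(-ins+\mathsf L_2)$ is diagonalizable with imaginary eigenvalues. Each scalar equation $\phi''-\mu\phi=f$ with $\mu\in i\R$ has a Schwartz solution on the half-line; for $\mu=0$ it is $I^2f$.

If $n\ne\pm1$, both eigenvalues are nonzero, and the decaying homogeneous solutions form a space of dimension two. If one of them has $\su(0)=\sbb'(0)=0$, then $\nu_0\|\su'\|^2+\kappa_0\|\sbb'\|^2=0$, so it vanishes. Hence both traces can be prescribed. If $n=1$, the eigenvalues are $0$ and $-is(\nu_0^{-1}+\kappa_0^{-1})=S^2$. The second has the stated eigenvector, which allows us to prescribe $\sbb'(0)$.
\end{proof}

\section{The weakly nonlinear system}\label{sec:nonlin}

\begin{proposition}\label{prop:app}
For every $N\ge1$ there is a real, divergence-free $\Wa$ of the form \eqref{eq:ansatz} which satisfies \eqref{eq:bc} exactly and solves \eqref{eq:system} with $F$ replaced by $F+R$, where
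\begin{equation}\label{eq:R}
\|\Gamma^jR\|_{H^\ell}\le C_\ell^{j+1}j!^\sigma\eps^{N-3\ell}\qquad(j,\ell\ge0,\ \tau\le T).
\end{equation}
Moreover,
\begin{equation}\label{eq:leading}
\begin{gathered}
W^o\in\chi\Wi+\alpha\eps\W_{\rm II}+\eps^2\sO^3,\qquad U+iB\in\A e^{i\theta}+\eps\sB,\\
\de_\zeta\su\in\frac{\kappa_0}{\nu_0}\Re\big(\de_Y\A|_0\,e^{i\theta-S\zeta}\big)+\eps\sS,\qquad
\de_\zeta\sbb\in-\Im\big(\de_Y\A|_0\,e^{i\theta-S\zeta}\big)+\eps\sS .
\end{gathered}
\end{equation}
\end{proposition}

The rest of the section is the proof. We write $\G$ for any finite sum of real-multilinear expressions in the unknown profiles, built from the operations of Section \ref{sec:ops}. It may change from one occurrence to the next. Such an expression is a profile. If the unknowns change by $\eps^l$ times a profile, so does $\G$.

\subsection{The equations in the three zones}
Call $W^o,W^b,W^s$ the three terms of \eqref{eq:ansatz}. The last two are divergence free by construction. Let $w_*=(w^o+w^b+w^s)|_0$. We add to the equations the term $-\delta w_*\de_y(W^b+W^s)$, which will be negligible in the end. We then split them into three groups, assigning each quadratic term to the thinner of the zones of its two factors. The coefficient of $\delta\de_yW^b$ in the layer and that of $\delta\de_yW^s$ in the sublayer are
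\begin{equation}\label{eq:coef}
w^o+w^b-w_*=-\int_0^Y\de_\theta U\,dY'+\eps^2O(1+Y),\qquad w^o+w^b+w^s-w_*=\eps\,O(1+\zeta).
\end{equation}
Multiplication by the factors denoted by $O$ is covered by Section \ref{sec:ops}.

The outer equation is
\begin{equation}\label{eq:O}
\de_tW^o+\mathsf LW^o+\nabla p^o=\eps^2\big(\chi'\Wi-\alpha\eps\,Q(W^o,W^o)+\eps^4\mathsf D\Delta W^o\big).
\end{equation}

In the layer, the equation for $w$ has the form $\eps^{-2}\de_Yp^b=c\,\eps^{-2}B+\G$. We solve it exactly by taking $p^b=-cIB+\eps^2\G$. Put $Z=U+iB$. We add the equation for $u$ to $i$ times the equation for $b$, and multiply by $\eps^2$. By \eqref{eq:deriv} and \eqref{eq:coef} the result is
\begin{equation}\label{eq:Z}
\mathsf HZ+\alpha\eps\,\mathsf J(Z,Z)+\eps^2\mathsf MZ=\eps^3\G,
\end{equation}
where $\mathsf H=-s\de_\theta+is$ and
\begin{align*}
\mathsf J(Z,\tilde Z)&=(\Re Z)\,\de_\theta\tilde Z-\Big(\int_0^Y\de_\theta\Re Z\,dY'\Big)\de_Y\tilde Z,\\
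\mathsf MZ&=\de_\tau Z+ic\,I\de_\theta Z-d\,\de_Y^2Z-\tfrac12(\nu_0-\kappa_0)\de_Y^2\bar Z .
\end{align*}

In the sublayer, the equation for $w$ is solved by a pressure $p^s=\eps^2\G$. In the other two equations the principal linear terms have size $\eps^{-1}$. The largest remaining terms are $\delta u^b\de_xW^s$, $\delta u^s\de_xW^b$ and $\delta(w^o+w^b+w^s-w_*)\de_yW^s$. They have size one, the last by \eqref{eq:coef}. Hence
\begin{equation}\label{eq:S}
(-s\de_\theta+\mathsf L_2-\mathsf D_2\de_\zeta^2)(\su,\sbb)^T=\eps\G .
\end{equation}

Finally, the boundary conditions \eqref{eq:bc} read
\begin{equation}\label{eq:BC}
w^o+\de_x(IU+\eps^2I\su)=0,\qquad U+\eps\su+\eps^2u^o=0,\qquad\de_YB+\de_\zeta\sbb+\eps^4\de_yb^o=0\qquad\text{on }y=0.
\end{equation}

\subsection{Cancellation of the resonant terms}
Since $\mathsf He^{in\theta}=is(1-n)e^{in\theta}$, the operator $\mathsf H$ is invertible except on the harmonic $n=1$. Let $A\in\sB$ be independent of $\theta$. Put $\Theta=\int_0^YA$, let a prime denote $\de_Y$, and define
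\[
\mathcal K(A)=K_2e^{2i\theta}+K_0,\qquad K_2=\frac{A^2-\Theta A'}{2s},\qquad K_0=-\frac{(\bar\Theta A)'}{2s}.
\]

\begin{lemma}[Dauxois--Young]\label{lem:cancel}
With $Z_0=Ae^{i\theta}$, we have $\mathsf H\mathcal K(A)+\mathsf J(Z_0,Z_0)=0$. The cubic term $\mathcal C(A)=\mathsf J(Z_0,\mathcal K(A))+\mathsf J(\mathcal K(A),Z_0)$ has no harmonic $n=1$.
\end{lemma}

\begin{proof}
We have $\int_0^Y\de_\theta\Re Z_0=\frac i2(\Theta e^{i\theta}-\bar\Theta e^{-i\theta})$. Therefore
\[
\mathsf J(Z_0,Z_0)=\tfrac i2(A^2-\Theta A')e^{2i\theta}+\tfrac i2(\bar\Theta A)',
\]
which proves the first claim. The coefficient of $e^{i\theta}$ in $\mathcal C(A)$ is
\[
i\big(\bar AK_2+\tfrac12\bar\Theta K_2'-\tfrac12\Theta K_0'+A\Re K_0\big).
\]
Multiplied by $2s$, the four terms in the bracket are
\begin{gather*}
|A|^2A-\Theta\bar AA',\qquad\tfrac12\bar\Theta AA'-\tfrac12|\Theta|^2A'',\\
\tfrac12\Theta A\bar A'+\Theta\bar AA'+\tfrac12|\Theta|^2A'',\qquad-|A|^2A-\tfrac12\bar\Theta AA'-\tfrac12\Theta A\bar A'.
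\end{gather*}
Their sum is zero.
\end{proof}

\subsection{Iteration}
We look for $Z$ in the form
\[
Z=Ae^{i\theta}+\alpha\eps\,\mathcal K(A)+\eps^2Z^\perp,\qquad Z^\perp_1=0,
\]
and take $\mathbf U=(W^o,A,Z^\perp,\su,\sbb)$ as the unknown. By Lemma \ref{lem:cancel}, equation \eqref{eq:Z} becomes
\[
\mathsf HZ^\perp+\mathsf M(Ae^{i\theta})+\alpha^2\mathcal C(A)=\eps\G,
\]
and the first harmonic of its left-hand side is $\de_\tau A-dA''-cIA$. Also $U_1=\frac12A+\eps^2\G$, and $U_n=\alpha\eps(\Re\mathcal K(A))_n+\eps^2\G$ for $n\neq\pm1$. Thus \eqref{eq:O}--\eqref{eq:BC} take the following form.
\begin{enumerate}
\item $W^o$ solves \eqref{eq:outer} with $f=\chi'\Wi+\eps\G$ and $h=\eps\G$. Here $h$ is the part of $(IU+\eps^2I\su)|_0$ with $n\neq\pm1$.
\item $\de_\tau A-dA''-cIA=\eps\G$, with $A|_0=\eps\G$ and $IA|_0=2i\,w^o_1|_0+\eps\G$.
\item $is(1-n)Z_n^\perp=-\big(\mathsf M(Ae^{i\theta})+\alpha^2\mathcal C(A)\big)_n+\eps\G$ for $n\neq1$.
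\item $(\su,\sbb)$ solves \eqref{eq:S}, with $\de_\zeta\sbb|_0=-\Im(A'e^{i\theta})|_0+\eps\G$, and with $\su_n|_0=-\alpha(\Re\mathcal K(A))_n|_0+\eps\G$ for $n\ne\pm1$.
\end{enumerate}
If the terms $\eps\G$ are regarded as given, this system is triangular. It is solved in the order (1), (2), (3), (4) by Lemmas \ref{lem:outer}, \ref{lem:layer} and \ref{lem:sub}, and the solution is polynomial in the data.

Let $\mathbf U^{(0)}=0$, and let $\mathbf U^{(l)}$ be the solution obtained when every $\G$ is evaluated at $\mathbf U^{(l-1)}$. By induction, $\mathbf U^{(l)}-\mathbf U^{(l-1)}$ is $\eps^{l-1}$ times a profile. So $\mathbf U^{(l)}$ satisfies (1)--(4) up to $\eps^l$ times profiles. We stop at $l=N+7$.

The traces $u|_0$ and $\de_yb|_0$ of the resulting field lie in $\eps^{l-4}\sT$. Moreover $w_*=\de_xh_*$ with $h_*\in\eps^l\sT$. For $n\ne\pm1$ this is the form of the boundary condition in \eqref{eq:outer}, and for $n=\pm1$ we can divide by $k$. Choose $\phi_0,\phi_1\in C_c^\infty([0,\infty))$ with $\phi_0(0)=\phi_1'(0)=1$ and $\phi_0'(0)=\phi_1(0)=0$. We add to $W^o$ the field
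\[
\big(\de_y\phi,\,-\de_x\phi,\,-\de_yb|_0\,\phi_1\big)^T\in\eps^{l-4}\sO^3,\qquad\phi=h_*\phi_0-u|_0\,\phi_1 .
\]
Then \eqref{eq:bc} holds exactly. The remainder $R$, which includes the term $\delta w_*\de_y(W^b+W^s)$, lies in $\eps^{l-5}(\sO+\sB+\sS)^3$. By \eqref{eq:deriv} and Plancherel's theorem in $x$, any profile $f$ in these three classes satisfies $\|\Gamma^jf\|_{H^\ell}\le C_\ell^{j+1}j!^\sigma\eps^{-2-3\ell}$. This proves \eqref{eq:R}.

\subsection{The leading terms}
All iterates agree with $\mathbf U^{(1)}$ up to $\eps$ times a profile. For $\mathbf U^{(1)}$, Lemma \ref{lem:outer} gives $W^o\in\chi\Wi+\eps^2\sO^3$. Hence $2iw_1^o|_0\in g+\eps^2\sT$ and $A\in\A+\eps^2\sB$. Since $A|_0=0$, we have $\mathcal K(A)|_0=0$, and Lemma \ref{lem:sub} gives the sublayer terms of \eqref{eq:leading}.

It remains to find the term of order $\eps$ in $W^o$. The velocity in \eqref{eq:inc} is parallel to $(m_0,-1)$, and $m_0\de_x-\de_y$ annihilates the phase. So $Q(\chi\Wi,\chi\Wi)\in\eps^2\sO^3$. By \eqref{eq:O}, the source in (1) therefore lies in $\chi'\Wi+\eps^2\sO^3$. Integration by parts gives $IK_0|_0=0$ and $IK_2|_0=s^{-1}\int_0^\infty A^2\,dY$. Thus
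\[
h\in\frac{\alpha\eps}s\Re\Big(e^{2i\theta}\int_0^\infty\A^2\,dY\Big)+\eps^2\sT .
\]
The linearity in Lemma \ref{lem:outer} completes the proof of Proposition \ref{prop:app}.\qed

\section{Stability on the slow time-scale}\label{sec:stab}

\begin{proposition}\label{prop:stab}
Let $\Wa$ be given by Proposition \ref{prop:app} with $N\ge20$, and let $V=\W-\Wa$. For each $j\ge0$,
\[
\sup_{t\le T\eps^{-2}}\|\Gamma^jV(t)\|\le C_j\,\eps^{N-7-j}.
\]
\end{proposition}

Let $\VV$ be the space of divergence-free $V=(u,w,b)^T\in H^1(\R^2_+)^3$ with $u|_0=w|_0=0$. Define $\mathcal L:\VV\to\VV'$ by
\[
\langle\mathcal LV,\Phi\rangle=\langle\mathsf LV,\Phi\rangle+\eps^6\langle\mathsf D\nabla V,\nabla\Phi\rangle .
\]
Let $V^\flat$ be the part of $V$ whose frequencies $k$ in $x$ satisfy $\big||k|-1\big|\le\frac14$, and let $V^\sharp=V-V^\flat$. Both parts belong to $\VV$. We measure the non-resonant part inside the layer by
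\[
[V]=\|\varrho u^\sharp\|+\|\varrho\,\de_xu^\sharp\|+\|\varrho b^\sharp\|,\qquad\varrho(y)=(1+y/\eps^2)^{-1}.
\]
Note that $\|\varrho\|_{L^2(\R_+)}=\eps$.

\subsection{The stationary problem in the moving frame}

\begin{lemma}\label{lem:stat}
Let $V\in\VV$ satisfy $-s\de_xV+\mathcal LV=G+H$, with $G\in L^2$ and $H\in\VV'$. Then
\begin{align}
\|\de_xV\|&\le C\big(\|V\|+\|G\|+\eps^{-6}\|H\|_{\VV'}\big),\label{eq:stat1}\\
[V]&\le C\big(\eps\|V\|+\eps^3\|\nabla V\|+\|G\|+\eps^{-6}\|H\|_{\VV'}\big).\label{eq:stat2}
\end{align}
\end{lemma}

\begin{proof}
By the Lax--Milgram theorem there is $\tilde V\in\VV$ with $(1-s\de_x+\mathcal L)\tilde V=H$ and $\|\tilde V\|_{H^1}\le C\eps^{-6}\|H\|_{\VV'}$. The difference $V-\tilde V$ solves the equation with the source $G+\tilde V$. So we may assume $H=0$. We take the Fourier transform in $x$ and work at fixed $k$, with norms in $y$ and $\nabla=(ik,\de_y)$.

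Testing with $V$ and taking the imaginary part gives $s|k|\|V\|\le\|V\|+\|G\|$. This proves \eqref{eq:stat1}. For $|k|\ge2/s$ it gives $|k|\|V\|\le C\|G\|$, which proves \eqref{eq:stat2} for those frequencies.

Now let $|k|\le2/s$ and $\big||k|-1\big|>\frac14$. The matrix $\mathsf N=-isk+\mathsf L_2$ then has a bounded inverse. Put $\mathbf v=(u,b)^T$, $\rho=\varrho\,\min(1,y/\eps^3)$ and
\[
(\phi_1,\phi_2)^T=\rho^2(\mathsf N^*)^{-1}\mathbf v,\qquad\varphi(y)=\int_0^ye^{y'-y}\phi_1(y')\,dy',\qquad\Phi=(\varphi',\,-ik\varphi,\,\phi_2)^T.
\]
We have $\varphi'=\phi_1-\varphi$ and $\varphi(0)=\varphi'(0)=0$, so $\Phi$ is an admissible test function. Since $\|\rho\|\le\eps$ and $|\rho'|\le2\eps^{-3}$,
\[
\|\varphi\|+\|\phi_2\|_{L^1}\le C\eps\|\rho\mathbf v\|,\qquad\|\Phi\|\le C\|\rho\mathbf v\|,\qquad\|\nabla\Phi\|\le C\big(\|\de_y\mathbf v\|+\eps^{-3}\|\rho\mathbf v\|\big).
\]
Also $\|w\|_{L^\infty}\le C\|V\|$, because $w'=-iku$. Therefore
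\[
\langle(-isk+\mathsf L)V,\Phi\rangle=\langle\mathsf N\mathbf v,(\phi_1,\phi_2)^T\rangle+c\langle w,\phi_2\rangle+O(\|V\|\|\varphi\|)=\|\rho\mathbf v\|^2+O(\eps\|V\|\|\rho\mathbf v\|).
\]
The viscous term is at most $C\eps^3\|\nabla V\|(\eps^3\|\nabla V\|+\|\rho\mathbf v\|)$, and the source term is at most $C\|G\|\|\rho\mathbf v\|$. Hence
\[
\|\rho\mathbf v\|\le C\big(\eps\|V\|+\eps^3\|\nabla V\|+\|G\|\big).
\]
Finally, $\|\mathbf v\|_{L^2(0,\eps^3)}\le\|\mathbf v\|_{L^2(\eps^3,2\eps^3)}+\eps^3\|\de_y\mathbf v\|$, and $\rho\ge\frac12$ on $(\eps^3,2\eps^3)$. So the same bound holds for $\|\varrho\mathbf v\|$. Plancherel's theorem concludes.
\end{proof}

\subsection{The linearized convection term}
Put $\U=\delta\Wa$ and $\cQ_iV=Q(\Gamma^i\U,V)+Q(V,\Gamma^i\U)$.

\begin{lemma}\label{lem:conv}
For $V\in\VV$, $i\ge0$ and $\tau\le T$,
\begin{align}
\|\cQ_iV\|&\le C^{i+1}i!^\sigma\big(\eps\|V\|+\eps\|\de_xV\|+\eps^3\|\de_yV\|\big),\label{eq:Q1}\\
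|\langle\cQ_0V,V\rangle|&\le C\eps^{-1}\|V\|^2,\label{eq:Q2}\\
|\langle\cQ_0V,V\rangle|&\le C\|V\|\big(\eps[V]+\eps^2\|V\|+\eps^2\|\de_xV\|\big).\label{eq:Q3}
\end{align}
\end{lemma}

\begin{proof}
Write $\mathscr P=\sO+\sB+\sS$. Every $f\in\mathscr P$ satisfies
\[
|\Gamma^if|+|\de_x\Gamma^if|+\min(y,1)\,|\de_y\Gamma^if|\le C^{i+1}i!^\sigma .
\]
By \eqref{eq:ansatz}, $\U\in\eps\mathscr P^3$, and its second component belongs to $\eps^3\mathscr P$. Together with Hardy's inequality $\|w/y\|\le2\|\de_yw\|=2\|\de_xu\|$, this gives \eqref{eq:Q1}. Next, $\langle Q(\U,V),V\rangle=0$ and $|\nabla\U|\le C\eps^{-1}$, which gives \eqref{eq:Q2}.

By \eqref{eq:leading}, $\U=\U^0+\U^1$ with
\[
\U^0=\alpha\eps\big(\Re(\A e^{i\theta}),\,0,\,\Im(\A e^{i\theta})\big)^T,\qquad\U^1\in\eps^2\mathscr P^3 .
\]
As above, $\|Q(V,\U^1)\|\le C\eps^2(\|V\|+\|\de_xV\|)$. The frequencies of $\U^0$ in $x$ lie within $O(\eps^2)$ of $\pm1$. Three numbers within $\frac14$ of $\pm1$ cannot add up to zero, so $\langle Q(V^\flat,\U^0),V^\flat\rangle=0$. Thus
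\[
\langle Q(V,\U^0),V\rangle=\langle Q(V^\sharp,\U^0),V\rangle+\langle Q(V^\flat,\U^0),V^\sharp\rangle .
\]
We have $|\de_x\U^0|+y|\de_y\U^0|\le C\eps\varrho$. Since $\varrho$ is decreasing, $\varrho|w^\sharp|\le\int_0^y\varrho|\de_xu^\sharp|$, and so $\|\varrho w^\sharp/y\|\le2\|\varrho\,\de_xu^\sharp\|$. Hence the first term is at most $C\eps[V]\|V\|$. The second involves only the components $u^\sharp$ and $b^\sharp$ of $V^\sharp$. It obeys the same bound, because $\|u^\flat\|+\|w^\flat/y\|\le C\|V\|$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:stab}}
The difference $V$ vanishes for $\tau\le-2$. It is smooth by Remark \ref{rmk:leray}, and it solves
\begin{equation}\label{eq:V}
\de_tV+\mathcal LV+\cQ_0V=-\delta Q(V,V)-R\qquad\text{in }\VV' .
\end{equation}
The vector field $\Gamma$ commutes with $\mathcal L$ and preserves the boundary conditions.

\emph{Step 1: the weighted derivatives.} Let $\Lambda\ge1$ be a constant to be chosen. In this proof $C$ is independent of $\Lambda$, while $C_\Lambda$ and the smallness of $\eps$ may depend on it. For $-2\le\tau\le T$ set
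\[
r=1+\Lambda(T-\tau),\qquad J=\big\lceil(1+\Lambda(T+2))\,\eps^{-3}\big\rceil,\qquad v_j=\frac{(\eps r)^j}{j!}\,\Gamma^jV\quad(0\le j\le J).
\]
Apply $\Gamma^j$ to \eqref{eq:V}. We write the result in two ways, using $\de_t=\eps^2\Gamma-s\de_x$ in the second:
\begin{align}
\de_tv_j+\frac{\eps^2\Lambda j}r\,v_j+\mathcal Lv_j&=-\cQ_0v_j-q_j-h_j&&(j\le J),\label{eq:evol}\\
-s\de_xv_j+\mathcal Lv_j&=G_j-h_j,\qquad G_j=-\eps\frac{j+1}r\,v_{j+1}-\cQ_0v_j-q_j&&(j<J).\label{eq:ell}
\end{align}
Here
\[
q_j=\sum_{i=1}^j\frac{(\eps r)^i}{i!}\cQ_iv_{j-i},\qquad h_j=\delta\sum_{i=0}^jQ(v_i,v_{j-i})+\frac{(\eps r)^j}{j!}\Gamma^jR .
\]
We use the quantities
\[
E_j=\|v_j\|,\qquad D_j=\eps^3\|\nabla v_j\|,\qquad\Xi_j=\|\de_xv_j\|,\qquad\eta_j=\|h_j\|_{\VV'} .
\]
Let $E,D,\eta$ be the $\ell^2$ norms of $(E_j),(D_j),(\eta_j)$ over $0\le j\le J$, and put
\[
K^2=\sum_{j\le J}jE_j^2,\qquad\Xi^2=\sum_{j<J}\frac{\Xi_j^2}{j+1}.
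\]

Since $\sigma<\frac43$, we have $\eps J^{\sigma-1}\to0$. Using $i!\le J^{i-1}$, we obtain for $1\le i\le J$
\begin{equation}\label{eq:geom}
\frac{(\eps r)^i}{i!}\,C^{i+1}i!^\sigma\le C^2\eps r\,\big(C\eps rJ^{\sigma-1}\big)^{i-1}\le C_\Lambda\,\eps\,2^{-i}.
\end{equation}
Hence \eqref{eq:Q1} gives
\begin{align}
\|q_j\|&\le C_\Lambda\,\eps\sum_{i=1}^j2^{-i}\big(\eps E_{j-i}+\eps\Xi_{j-i}+D_{j-i}\big),\label{eq:q}\\
\|G_j\|&\le\eps\frac{j+1}rE_{j+1}+C(\eps E_j+\eps\Xi_j+D_j)+\|q_j\| .\label{eq:G}
\end{align}

\emph{Step 2: recovery of the derivative in $x$.} Apply \eqref{eq:stat1} to \eqref{eq:ell}, divide by $\sqrt{j+1}$, and take the $\ell^2$ norm over $j<J$. In the sum \eqref{eq:q} we use $j+1\ge j-i+1$ and Young's convolution inequality. This gives
\[
\Xi\le C\big(E+\eps K+\eps\Xi+D+\eps^{-6}\eta\big)+C_\Lambda\eps(\eps E+\eps\Xi+D).
\]
For small $\eps$ we conclude that
\begin{equation}\label{eq:Xi}
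\Xi\le C\big(E+\eps K+D+\eps^{-6}\eta\big).
\end{equation}

\emph{Step 3: the energy inequality.} For $j<J$, we combine \eqref{eq:Q3}, estimate \eqref{eq:stat2} for \eqref{eq:ell}, and \eqref{eq:G}:
\[
|\langle\cQ_0v_j,v_j\rangle|\le C\eps^2\frac{j+1}rE_jE_{j+1}+CE_j\big(\eps^2E_j+\eps^2\Xi_j+\eps D_j+\eps\|q_j\|+\eps^{-5}\eta_j\big).
\]
For $j=J$ we use \eqref{eq:Q2} and the inequality $\eps^{-1}\le\eps^2J/r$:
\[
|\langle\cQ_0v_J,v_J\rangle|\le C\eps^2\frac JrE_J^2 .
\]
By the Cauchy--Schwarz inequality and \eqref{eq:q},
\begin{gather*}
\sum_{j<J}(j+1)E_jE_{j+1}\le K^2+E^2,\qquad\sum_{j<J}E_j\Xi_j\le(E+K)\Xi,\\
\sum_{j\le J}E_j\|q_j\|\le C_\Lambda\big(\eps^2E^2+\eps^2(E+K)\Xi+\eps ED\big).
\end{gather*}
Now test \eqref{eq:evol} with $v_j$ and sum over $j$. With $d_0=\min(\nu_0,\kappa_0)$ we obtain
\[
\frac12\frac{d}{dt}E^2+\frac{\eps^2\Lambda}rK^2+d_0D^2\le\frac{C_1\eps^2}rK^2+C_\Lambda\Big(\eps^2E^2+\eps ED+\eps^2(E+K)\Xi+\eps^{-5}\eta E+\eps^{-3}\eta D\Big),
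\]
where $C_1$ does not depend on $\Lambda$. We choose $\Lambda=C_1+1$. By \eqref{eq:Xi} and Young's inequality, for small $\eps$,
\[
C_\Lambda\eps^2(E+K)\Xi\le\frac{\eps^2}rK^2+C'_\Lambda\big(\eps^2E^2+\eps^2D^2+\eps^{-10}\eta^2\big).
\]
The terms in $K^2$ are now absorbed. From here on $\Lambda$ is fixed, and another use of Young's inequality gives
\begin{equation}\label{eq:energy}
\frac d{dt}E^2+d_0D^2\le C\big(\eps^2E^2+\eps^{-12}\eta^2\big).
\end{equation}

\emph{Step 4: the nonlinear term.} Integration by parts gives $\|Q(v,\tilde v)\|_{\VV'}\le C\|v\|_{L^4}\|\tilde v\|_{L^4}$, and $\|v\|_{L^4}^2\le C\|v\|\|v\|_{H^1}$. We use Young's convolution inequality with $\|\cdot\|_{\ell^1}\le(J+1)^{1/2}\|\cdot\|_{\ell^2}$ for the quadratic term, and \eqref{eq:R} and \eqref{eq:geom} for the remainder. Thus
\[
\eta\le C\eps^{-3/2}E\,(E+\eps^{-3}D)+C\eps^N .
\]
As long as $E\le\eps^{12}$, it follows that $\eps^{-12}\eta^2\le C\eps^3(E^2+D^2)+C\eps^{2N-12}$. Then \eqref{eq:energy} becomes
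\[
\frac d{dt}E^2\le C\eps^2E^2+C\eps^{2N-12}.
\]
The time interval has length $(T+2)\eps^{-2}$, so Gronwall's lemma gives $E\le C\eps^{N-7}$. Since $N\ge20$, this improves the bound $E\le\eps^{12}$. By continuity the estimate holds up to $\tau=T$. The proposition follows because $r\ge1$.\qed

\subsection{Proofs of Theorems \ref{thm:main1} and \ref{thm:main2}}
We pass from $L^2$ to $H^\ell$ at the cost of a fixed power of $\eps$. Let $a_\ell^j=\sum_{i\le j}\|\Gamma^iV\|_{H^\ell}$, at a fixed time. By \eqref{eq:V},
\[
-s\de_x\Gamma^jV+\mathcal L\Gamma^jV=-\eps^2\Gamma^{j+1}V-\sum_{i=0}^j\binom ji\cQ_i\Gamma^{j-i}V-\delta\,\Gamma^jQ(V,V)-\Gamma^jR .
\]
Testing with $\Gamma^jV$ and using the $L^4$ inequality gives
\[
\eps^6a_1^j\le C\big(\eps^{-1}a_0^{j+1}+a_0^ja_1^j+\eps^N\big).
\]
For $\ell\ge1$ we use the standard regularity estimate for the Stokes and Neumann problems in the half-plane (see \cite[Chapter IV]{Galdi}). It bounds the $H^{\ell+1}$ norm of a solution by its $H^1$ norm and the $H^{\ell-1}$ norm of the source. We also have $\|\Gamma^i\U\|_{W^{\ell,\infty}}\le C\eps^{-3\ell}$ and $\|Q(v,\tilde v)\|_{H^{\ell-1}}\le C\|v\|_{H^{\ell+1}}\|\tilde v\|_{H^\ell}$. Therefore
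\[
\eps^6a_{\ell+1}^j\le C\big(\eps^{-3\ell}a_\ell^{j+1}+a_\ell^ja_{\ell+1}^j+\eps^{N-3\ell}\big).
\]
In both inequalities the quadratic term is absorbed once $a_\ell^j\le\eps^7$. We start from Proposition \ref{prop:stab} and argue by induction on $\ell$. For $N$ large this gives $a_\ell^j\le C\eps^{N-n(\ell,j)}$, where $n(\ell,j)$ does not depend on $N$. Since $N$ is arbitrary, Theorem \ref{thm:main1} follows.

For Theorem \ref{thm:main2}, take the order of $\Wa$ so large that $\|\W-\Wa\|_{H^3}\le C\eps^2$. Then $\W-\Wa=O(\eps^2)$ in $W^{1,\infty}$. The bound on $\de_x\W$ and \eqref{eq:exp1}--\eqref{eq:exp3} are read off from \eqref{eq:ansatz} and \eqref{eq:leading}. For $y\ge\eps$ we have $\zeta\ge Y\ge\eps^{-1}$, so the layer and sublayer terms are smaller than any power of $\eps$. This gives \eqref{eq:exp4}.\qed

\appendix
\section{A lemma on rational multipliers}

The following elementary fact lets us treat all harmonics in the outer region at once, whether they propagate, are evanescent, or form the mean flow.

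\begin{lemma}\label{lem:rational}
Let $\mathsf r(m)=q(m)/\big((m-m_+)(m-m_-)\big)$, where $q$ is a polynomial of degree at most two and $\pm\Im m_\pm>0$. For $1\le p\le\infty$, the operator $\mathsf r(-i\de_y)$ is bounded on $L^p(\R)$, with norm at most $5\sup_\R|\mathsf r|$.
\end{lemma}

\begin{proof}
Write $\mathsf r=c_0+\sum_\pm c_\pm(m-m_\pm)^{-1}$. Letting $m\to\infty$ gives $|c_0|\le\sup|\mathsf r|$. The function $(m-m_\pm)^{-1}$ is the Fourier transform of a one-sided exponential whose $L^1$ norm is $|\Im m_\pm|^{-1}$. By the residue theorem in the upper half-plane,
\[
\frac{\pi|c_+|}{2(\Im m_+)^2}=\Big|\int_\R\frac{\mathsf r(m)}{(m-\bar m_+)^2}\,dm\Big|\le\frac{\pi\sup|\mathsf r|}{\Im m_+}.
\]
So $|c_+|\le2\,\Im m_+\sup|\mathsf r|$. The same argument in the lower half-plane bounds $c_-$.
\end{proof}

\end{document}
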